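\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\sgn}{sgn}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{oq}{Open Question}
\newtheorem*{remarks}{Remarks}

\begin{document}

\title[Sum Rules for Stark Operators]{Sum Rules for Stark Operators with Square Integrable Perturbations}
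\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the spectral data of $-d^2/dx^2+x+q(x)$ with $q\in L^2$, on the half-line and on the line. On the half-line, $\frac14\int q^2$ is the sum of an entropy of the norming constants and a logarithmic energy of the eigenvalues relative to the Airy zeros. Up to a shift of the spectrum, all data for which this sum is finite occur. On the line, the spectral measures are exactly the measures $e^{f(E)}\,dE$ with $f\in\dot H^{1/2}(\bbR)$, and $q\mapsto f$ is a homeomorphism that preserves norms up to a constant factor. In particular, an $L^2$ perturbation of the whole-line Stark operator has no singular spectrum.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

This paper concerns the inverse spectral problem for
\begin{equation}\label{1.1}
H_q=-\frac{d^2}{dx^2}+x+q(x)
\end{equation}
which describes a particle in a constant electric field. The perturbation $q$ is real and square integrable, and we assume nothing else about it. We ask exactly which spectral data arise.

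Without the field, this question was answered by Killip--Simon \cite{KS2}, following their solution \cite{KS1} of the corresponding problem for Jacobi matrices. The answer rests on a sum rule, that is, an identity between the size of the perturbation and a sum of spectral terms whose signs are under control.

With the field, the inverse problem on the line has been studied since Calogero--Degasperis \cite{CD}; see Graffi--Harrell \cite{GH}, Kachalov--Kurylev \cite{KK}, and Its--Sukhanov \cite{IS}. On the half-line, Toloza--Uribe \cite{TU} found the asymptotics of the spectral data for $q$ in weighted Sobolev spaces. These works require smoothness of $q$, or decay well beyond $L^2$. For rough perturbations there are theorems on the stability of absolutely continuous spectrum, due to Kiselev \cite{Kis}, Killip \cite{Kil}, Christ--Kiselev \cite{CK}, and Perelman \cite{Per}. They allow slower decay than we do, but they give no converse. To our knowledge, the characterization problem for $L^2$ has been open on both the half-line and the line. We solve it in both cases.

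Consider first $H_q$ on $L^2(0,\infty)$ with a Dirichlet condition at $0$. Its spectrum consists of simple eigenvalues $\lambda_1<\lambda_2<\cdots$. If $\varphi_n$ are the real normalized eigenfunctions, the norming constants are
\begin{equation}\label{1.2}
w_n=\varphi_n'(0)^2
\end{equation}
The spectral measure is $\sum w_n\delta_{\lambda_n}$, and it determines the potential by Marchenko's uniqueness theorem \cite{Mar}. For $q=0$, we have $w_n=1$ and $\lambda_n=\alpha_n$, where $-\alpha_n$ is the $n$th zero of $\Ai$. Recall that
\begin{equation}\label{1.3}
\alpha_n\asymp n^{2/3},\qquad \alpha_{n+1}-\alpha_n\asymp n^{-1/3}
\end{equation}
Let $G(t)=t-1-\log t$. This function is convex and nonnegative on $(0,\infty)$ and vanishes only at $1$. Put
\begin{equation}\label{1.4}
\calW(w)=\sum_n G(w_n),\qquad
\calE(\lambda)=\sum_{m\ne n}G\biggl(\frac{\lambda_m-\lambda_n}{\alpha_m-\alpha_n}\biggr)
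\end{equation}
where the second sum is over ordered pairs.

\begin{theorem}\label{T1.1}
Let $\lambda_1<\lambda_2<\cdots$ be real and let $w_n>0$. These are the eigenvalues and norming constants of $H_q$ for some real $q\in L^2(0,\infty)$ if and only if
\begin{enumerate}
\item[(i)] $\calW(w)<\infty$,
\item[(ii)] $\calE(\lambda)<\infty$,
\item[(iii)] $\lambda_n-\alpha_n\to0$.
\end{enumerate}
In that case,
\begin{equation}\label{1.5}
\frac14\int_0^\infty q(x)^2\,dx=\calW(w)+\calE(\lambda)
\end{equation}
\end{theorem}

\begin{remarks}
1. Condition (i) is equivalent to $\sum(w_n-1)^2<\infty$. Condition (iii) only fixes an additive constant in $q$, since we will see that (ii) forces $\lambda_n-\alpha_n$ to converge.

\smallskip
2. The eigenvalues and the norming constants are independent of each other. Thus (ii) and (iii) characterize the possible spectra, and (i) parametrizes every isospectral set. Each such set has a unique element of least norm, namely the one with all $w_n=1$.
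\end{remarks}

Now consider $H_q$ on $L^2(\bbR)$ with $q\in L^2(\bbR)$. It is limit point at both ends by the Faris--Lavine theorem \cite[Thm.~X.38 and its corollary]{RS}. We will show that $H_q\psi=z\psi$ has a solution $\psi(x,z)$ which is nontrivial and $L^2$ at $+\infty$ for every $z$, is real entire in $z$, and obeys
\begin{equation}\label{1.6}
\psi(0,z)/\Ai(-z)\ \text{ is of bounded type in }\bbC_+
\end{equation}
Here bounded type means a quotient of bounded analytic functions. This solution is unique up to a real constant factor. If $q$ vanishes for large $x$, it is the solution equal to $\Ai(x-z)$ there.

The spectral measure $\rho_q$ is the measure for which $g\mapsto\int g(x)\psi(x,E)\,dx$ extends to a unitary map of $L^2(\bbR)$ onto $L^2(d\rho_q)$ that diagonalizes $H_q$; see \cite{GZ,KST}. It is defined up to a positive factor, and $\rho_0$ is Lebesgue measure. Set
\begin{equation}\label{1.7}
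[f]^2=\iint_{\bbR^2}\frac{(f(E)-f(E'))^2}{(E-E')^2}\,dE\,dE'
\end{equation}
and let $\calH=\dot H^{1/2}(\bbR)$ be the Hilbert space of real functions with $[f]<\infty$, modulo constants.

\begin{theorem}\label{T1.2}
A measure on $\bbR$ is the spectral measure of $H_q$ for some real $q\in L^2(\bbR)$ if and only if it has the form $e^{f(E)}\,dE$ with $[f]<\infty$. The resulting map $q\mapsto f$ is a homeomorphism of real $L^2(\bbR)$ onto $\calH$, and
\begin{equation}\label{1.8}
\int_{-\infty}^\infty q(x)^2\,dx=\frac{1}{2\pi^2}\,[f]^2
\end{equation}
\end{theorem}

\begin{remarks}
1. In particular, the spectrum is purely absolutely continuous for every $q\in L^2(\bbR)$. Without the field, $L^2$ potentials can have embedded singular spectrum \cite{KS2}. With the field, Naboko--Pushnitskii \cite{NP} produced embedded eigenvalues with decay just slower than $\abs{x}^{-1/2}$.

\smallskip
2. The nearest relative of Theorem~\ref{T1.2} is the strong Szeg\H{o} theorem on the unit circle, in the sharp form due to Ibragimov and Golinskii--Ibragimov; see \cite[Ch.~6]{OPUC}.
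\end{remarks}

The results of \cite{Kil} suggest a larger class, about which our theorems say nothing.

\begin{oq}
Which spectral measures arise when one only assumes $\int q(x)^2(1+\abs{x})^{-1/2}\,dx<\infty$?
\end{oq}

As in \cite{KS1}, we prove each sum rule as two inequalities, both of which come from semicontinuity. We do not begin with a trace formula for smooth potentials. We begin with an exact identity for finite Jacobi matrices, which is the algebra behind the tridiagonal model of Dumitriu--Edelman \cite{DE}. The link between such models and sum rules is due to Gamboa--Nagel--Rouault \cite{GNR}. That the spectral edge of this model scales to an operator of the form \eqref{1.1} was proposed by Edelman--Sutton \cite{ES} and proved by Ram\'{\i}rez--Rider--Vir\'ag \cite{RRV}, whose compactness argument we adapt. Our proofs use no probability.

Section~\ref{s2} contains the finite identity and Section~\ref{s3} the scaling limit. Theorem~\ref{T1.1} is proved in Section~\ref{s4}. Section~\ref{s5} constructs $\psi$ and the Jost function. In Section~\ref{s6}, we obtain Theorem~\ref{T1.2} by moving the boundary point in Theorem~\ref{T1.1} to $-\infty$.

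\section{A Sum Rule for Finite Matrices}\label{s2}

Let $J$ be an $N\times N$ Jacobi matrix with diagonal entries $b_1,\dots,b_N$ and off-diagonal entries $a_1,\dots,a_{N-1}>0$. Let $x_1>\dots>x_N$ be its eigenvalues, and let $p_n$ be the squared first component of the $n$th unit eigenvector. Every choice of decreasing $x_n$ and of $p_n>0$ with $\sum p_n=1$ comes from exactly one $J$.

Our reference matrix $J^0$ has $b_k=0$ and $a_k=\sqrt{N-k}$. Its eigenvalues $\zeta_1>\dots>\zeta_N$ are the zeros of the monic Hermite polynomial $P_N$ for the weight $e^{-x^2/2}$. Since $P_N''-xP_N'+NP_N=0$,
\begin{equation}\label{2.1}
2\sum_{m:\,m\ne n}\frac1{\zeta_n-\zeta_m}=\frac{P_N''(\zeta_n)}{P_N'(\zeta_n)}=\zeta_n
\end{equation}
Define
\begin{equation}\label{2.2}
\calC(J)=\frac12\sum_{k=1}^N b_k^2+\sum_{k=1}^{N-1}(N-k)\,G\biggl(\frac{a_k^2}{N-k}\biggr)
\end{equation}

\begin{theorem}\label{T2.1}
For every $J$,
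\begin{equation}\label{2.3}
\calC(J)=\frac12\sum_n(x_n-\zeta_n)^2+\sum_nG(Np_n)
+\sum_{m\ne n}G\biggl(\frac{x_m-x_n}{\zeta_m-\zeta_n}\biggr)
\end{equation}
\end{theorem}

\begin{proof}
Let $e_1$ be the first basis vector. Computing the squared determinant of $(e_1,Je_1,\dots,J^{N-1}e_1)$ in the standard basis and in an eigenbasis gives
\begin{equation}\label{2.4}
\prod_k a_k^{2(N-k)}=\prod_np_n\prod_{m\ne n}\abs{x_m-x_n}
\end{equation}
For $J^0$, all $p_n$ equal $1/N$, because
\[
\langle e_1,(z-J^0)^{-1}e_1\rangle=\frac{P_{N-1}(z)}{P_N(z)}=\frac{P_N'(z)}{NP_N(z)}
\]
Write $r_{mn}=(x_m-x_n)/(\zeta_m-\zeta_n)$. Apply \eqref{2.4} and the trace identity $\sum b_k^2+2\sum a_k^2=\sum x_n^2$ to both $J$ and $J^0$. This gives
\[
\calC(J)=\frac12\sum_n(x_n^2-\zeta_n^2)-\sum_n\log(Np_n)-\sum_{m\ne n}\log r_{mn}
\]
Now $\sum(Np_n-1)=0$, and by \eqref{2.1},
\[
\sum_{m\ne n}(r_{mn}-1)=\sum_n\zeta_n(x_n-\zeta_n)
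\]
Combining these three identities yields \eqref{2.3}.
\end{proof}

\section{The Scaling Limit at the Edge}\label{s3}

Let $h=N^{-1/3}$. Given an $N\times N$ Jacobi matrix $J_N$, set
\begin{equation}\label{3.1}
A_N=h^{-1/2}\bigl(2\sqrt N-J_N\bigr),\quad
\lambda_n^N=h^{-1/2}\bigl(2\sqrt N-x_n\bigr),\quad w_n^N=Np_n
\end{equation}
When $J_N=J^0$, we write $\alpha_n^N$ for $\lambda_n^N$. Then \eqref{2.3} becomes
\begin{equation}\label{3.2}
\calC(J_N)=\frac h2\sum_n(\lambda_n^N-\alpha_n^N)^2+\sum_nG(w_n^N)
+\sum_{m\ne n}G\biggl(\frac{\lambda^N_m-\lambda^N_n}{\alpha^N_m-\alpha^N_n}\biggr)
\end{equation}
Let $d_k=a_k-\sqrt{N-k}$ for $k<N$, and let $d_N=0$. Define a step function by
\begin{equation}\label{3.3}
q_N(x)=-h^{-1/2}(b_k+2d_k),\qquad (k-1)h<x\le kh,\quad 1\le k\le N
\end{equation}
and $q_N(x)=0$ for $x>Nh$. Note that $\norm{q_N}_2^2=\sum(b_k+2d_k)^2$.

\begin{theorem}\label{T3.1}
Suppose $\sup_N\calC(J_N)<\infty$. Then $q_N$ is bounded in $L^2(0,\infty)$. Along any subsequence on which $q_N\to q$ weakly,
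\begin{equation}\label{3.4}
\tfrac14\norm{q}_2^2\le\liminf\calC(J_N)
\end{equation}
and, for each $n$,
\begin{equation}\label{3.5}
\lambda_n^N\to\lambda_n(q),\qquad w_n^N\to w_n(q)
\end{equation}
In particular, $\alpha_n^N\to\alpha_n$. Moreover, there is an absolute constant $c>0$ with
\begin{equation}\label{3.6}
\alpha_n^N\ge c\,\alpha_n,\qquad 1\le n\le N
\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: The coefficients.} Since $G(s^2)=(s-1)^2+2G(s)$, the $k$th term of the second sum in \eqref{2.2} is at least $d_k^2$. Hence
\begin{equation}\label{3.7}
\sup_N\sum_k(b_k^2+d_k^2)<\infty
\end{equation}
and $q_N$ is bounded in $L^2$. For $k\le N/2$, we have $d_k/\sqrt{N-k}\to0$ uniformly, so
\begin{equation}\label{3.8}
(N-k)\,G\biggl(\frac{a_k^2}{N-k}\biggr)=(2+o(1))\,d_k^2
\end{equation}
uniformly in such $k$. Also $\frac12b^2+2d^2\ge\frac14(b+2d)^2$, with equality when $b=2d$. As $Nh\to\infty$, weak lower semicontinuity of the norm gives \eqref{3.4}.

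\smallskip
\emph{Step 2: Coercivity.} For $u,v\in\bbR^N$, let $(u,v)=h\sum u_kv_k$, and set the components with indices $0$ and $N+1$ equal to zero. With $s_k=\sqrt{1-k/N}$, we have $(u,A_Nv)=Q_N^0(u,v)+Q_N^1(u,v)$, where
\begin{align*}
Q_N^0(u,v)&=\frac1h\sum_{k=0}^N\bigl[s_k(u_{k+1}-u_k)(v_{k+1}-v_k)\\
&\qquad\qquad\quad+(1-s_k)(u_kv_k+u_{k+1}v_{k+1})\bigr]\\
Q_N^1(u,v)&=-h^{1/2}\sum_{k=1}^N\bigl[b_ku_kv_k+d_k(u_kv_{k+1}+u_{k+1}v_k)\bigr]
\end{align*}
Let $\bar u$ be the piecewise linear function with $\bar u(kh)=u_k$ which vanishes for $x\ge(N+1)h$. Direct integration shows that
\begin{equation}\label{3.9}
(u,u)=\norm{\bar u}_2^2+\tfrac16h^2\norm{\bar u'}_2^2\le3\norm{\bar u}_2^2
\end{equation}
For functions with $\varphi(0)=0$, put $\norm{\varphi}_*^2=\int_0^\infty(\varphi'^2+x\varphi^2)\,dx$. Sets bounded in this norm are precompact in $L^2$ and in the uniform norm.

Since $1-s_k\ge kh^3/2$ and $u_k^2+u_{k+1}^2\ge\frac12(u_{k+1}-u_k)^2$,
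\begin{equation}\label{3.10}
Q_N^0(u,u)\ge\frac1{4h}\sum_k(u_{k+1}-u_k)^2+\frac h4\sum_k kh\,u_k^2\ge c\norm{\bar u}_*^2
\end{equation}
Together with \eqref{3.9} and the min-max principle, this proves \eqref{3.6}. By \eqref{3.7} and the Schwarz inequality,
\[
\abs{Q_N^1(u,u)}\le C\norm{\bar u}_\infty(u,u)^{1/2}\le C\norm{\bar u}_*(u,u)^{1/2}
\]
Therefore, with constants independent of $N$,
\begin{equation}\label{3.11}
(u,A_Nu)\ge c\norm{\bar u}_*^2-C(u,u)
\end{equation}

\smallskip
\emph{Step 3: Convergence of the forms.} Suppose that $u=u^N$ are vectors with $\norm{\bar u}_*$ bounded and $\bar u\to\varphi$ uniformly. Then $\bar u'\to\varphi'$ weakly in $L^2$. Let $\chi\in C_c^\infty([0,\infty))$, and let $v_k=\chi(kh)$ for $1\le k\le N$. We claim that
\begin{equation}\label{3.12}
(u,A_Nv)-\chi(0)\frac{u_1}h\to\int_0^\infty\bigl(\varphi'\chi'+(x+q)\varphi\chi\bigr)\,dx
\end{equation}
Subtracting $\chi(0)u_1/h$ has the effect of replacing $v_0=0$ by $\chi(0)$ in $Q_N^0$. Only indices $k\le C/h$ contribute. For these, $s_k\to1$ and $h^{-2}(1-s_k)-kh/2\to0$ uniformly. This accounts for $\int(\varphi'\chi'+x\varphi\chi)$.

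Next, $h^{1/2}\sum_{k\le C/h}(\abs{b_k}+\abs{d_k})$ is bounded, by \eqref{3.7}. By uniform convergence, $Q_N^1(u,v)=\int q_N\varphi\chi+o(1)$. This proves \eqref{3.12}.

\smallskip
\emph{Step 4: The spectral data.} The space $C_c^\infty(0,\infty)$ is a form core for $H_q$. Sample an $n$-dimensional subspace of it at the points $kh$. Then \eqref{3.12} and the min-max principle give
\begin{equation}\label{3.13}
\limsup\lambda_n^N\le\lambda_n(q)
\end{equation}

Normalize the first $n$ eigenvectors of $A_N$ by $(u,u)=1$. By \eqref{3.11} and \eqref{3.13}, their eigenvalues are bounded and their interpolants are bounded in $\norm{\cdot}_*$. So any subsequence has a further subsequence along which these eigenvalues converge and the interpolants converge uniformly and in $L^2$. The limit functions are orthonormal by \eqref{3.9}. By \eqref{3.12} with $\chi(0)=0$, they are eigenfunctions of $H_q$ for the limiting eigenvalues. Since $H_q$ has simple spectrum, these are $n$ distinct eigenvalues. By \eqref{3.13}, they must be $\lambda_1(q),\dots,\lambda_n(q)$.

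Finally, apply \eqref{3.12} to the $n$th eigenvector, with $\chi(0)=1$. If $\varphi=\pm\varphi_n$ is its limit, then
\[
\frac{u_1}h\to\int_0^\infty\bigl((\lambda_n-x-q)\varphi\chi-\varphi'\chi'\bigr)\,dx=\varphi'(0)
\]
Since $w_n^N=Nhu_1^2=(u_1/h)^2$, this completes the proof of \eqref{3.5}.
\end{proof}

We also need the continuum version of \eqref{3.5}.

\begin{lemma}\label{L3.2}
If $q_j\to q$ weakly in $L^2(0,\infty)$, then $\lambda_n(q_j)\to\lambda_n(q)$ and $w_n(q_j)\to w_n(q)$ for each $n$.
\end{lemma}

\begin{proof}
The bound $\abs{\int q_j\varphi^2}\le C\norm{\varphi}_*\norm{\varphi}_2$ gives the analog of \eqref{3.11}. If $\varphi_j\to\varphi$ uniformly, then $\int q_j\varphi_j\chi\to\int q\varphi\chi$. Step 4 now applies, with $\varphi_j'(0)$ in place of $u_1/h$.
\end{proof}

\section{The Half-Line Theorem}\label{s4}

We construct approximating matrices twice, first from the potential and then from the spectral data.

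\begin{proposition}\label{P4.1}
The spectral data of any real $q\in L^2(0,\infty)$ obey
\[
\calW(w)+\calE(\lambda)\le\tfrac14\norm{q}_2^2
\]
\end{proposition}

\begin{proof}
For $k\le N/2$, let
\[
b_k=2d_k=-\tfrac12h^{-1/2}\int_{(k-1)h}^{kh}q(x)\,dx
\]
and let $b_k=d_k=0$ otherwise. As $\abs{d_k}\le\norm q_2$, this defines a Jacobi matrix $J_N$ for large $N$. The function $q_N$ consists of local averages of $q$, so $q_N\to q$ in $L^2$. By \eqref{3.8}, $\calC(J_N)\to\frac14\norm q_2^2$. All terms in \eqref{3.2} are nonnegative, so \eqref{3.5} and Fatou's lemma give the result.
\end{proof}

\begin{proposition}\label{P4.2}
If $(\lambda,w)$ obeys {\rm(i)--(iii)} of Theorem~\ref{T1.1}, then it is the spectral data of a real $q\in L^2(0,\infty)$ with
\[
\tfrac14\norm q_2^2\le\calW(w)+\calE(\lambda)
\]
\end{proposition}

\begin{proof}
Write $\delta_n=\lambda_n-\alpha_n$. Suppose first that $\delta_n=0$ and $w_n=1$ for $n>n_0$. For large $N$, the numbers $\alpha_n^N+\delta_n$ increase with $n$. So there is a matrix $J_N$ with
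\[
\lambda_n^N=\alpha_n^N+\delta_n,\qquad p_n=\frac{w_n}{N+\kappa},\qquad\text{where }\kappa=\sum_n(w_n-1)
\]
Consider the three sums in \eqref{3.2}. The first tends to zero, because of the factor $h$. The second equals
\[
-\sum_n\log w_n+N\log(1+\kappa/N)
\]
and so tends to $\calW(w)$. In the third, a term vanishes unless one of its indices is at most $n_0$. If the other index $n$ is large, \eqref{3.6} and \eqref{1.3} bound the term by $Cn^{-4/3}$, uniformly in large $N$. By dominated convergence, the third sum tends to $\calE(\lambda)$.

Thus $\calC(J_N)\to\calW(w)+\calE(\lambda)$. By Theorem~\ref{T3.1}, any weak limit point of $q_N$ has the required properties.

In the general case, let $T_j(t)=\sgn(t)\max(\abs t-1/j,0)$, and put
\[
\lambda_n^{(j)}=\alpha_n+T_j(\delta_n),\qquad
w_n^{(j)}=\begin{cases}w_n&n\le j\\1&n>j\end{cases}
\]
By (iii), these data differ from the free ones in finitely many places. Since $T_j$ is nondecreasing and $1$-Lipschitz, each ratio $(\lambda_m^{(j)}-\lambda_n^{(j)})/(\alpha_m-\alpha_n)$ lies between $1$ and the corresponding ratio for $\lambda$. Hence $\lambda^{(j)}$ is strictly increasing and $\calE(\lambda^{(j)})\le\calE(\lambda)$. The case already treated provides potentials $q_j$ with $\frac14\norm{q_j}_2^2\le\calW(w)+\calE(\lambda)$. Take a weak limit point and use Lemma~\ref{L3.2}.
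\end{proof}

It remains to show that (iii) is necessary. We prove a quantitative statement, which will be used again in the next section.

\begin{lemma}\label{L4.3}
If $\calE(\lambda)\le K$, there is a real number $\gamma$ such that
\begin{equation}\label{4.1}
\abs{\lambda_n-\alpha_n-\gamma}\le C_K\,n^{-1/3}\log(n+1)
\end{equation}
where $C_K$ depends only on $K$.
\end{lemma}

\begin{proof}
Let $\delta_n=\lambda_n-\alpha_n$ and $t_{ij}=(\delta_i-\delta_j)/(\alpha_i-\alpha_j)$. For all $t>-1$,
\[
\abs t\le C\bigl(G(1+t)^{1/2}+G(1+t)\bigr)
\]
Let $I=\{n,\dots,n+k-1\}$. By the Schwarz inequality, the sum of $\abs{t_{ij}}$ over distinct $i,j\in I$ is at most $C(k\sqrt K+K)\le C_Kk$. Thus, by \eqref{1.3},
\begin{equation}\label{4.2}
\frac1{k^2}\sum_{i,j\in I}\abs{\delta_i-\delta_j}\le C_K\frac{\alpha_{n+k}-\alpha_n}k\le C_K\max(n,k)^{-1/3}
\end{equation}
Let $\mu_s(n)$ be the mean of $\delta_i$ over $n\le i<n+2^s$. By \eqref{4.2},
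\[
\abs{\mu_{s+1}(n)-\mu_s(n)}+\abs{\mu_s(n+1)-\mu_s(n)}\le C_K\max(n,2^s)^{-1/3}
\]
So $\mu_s(n)$ has a limit $\gamma$ as $s\to\infty$, and $\gamma$ does not depend on $n$. Since $\mu_0(n)=\delta_n$, summing over $s$ gives \eqref{4.1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.1}]
Proposition~\ref{P4.2} shows that (i)--(iii) are sufficient. Conversely, let $q\in L^2(0,\infty)$ have data $(\lambda,w)$. Proposition~\ref{P4.1} gives (i) and (ii). With $\gamma$ as in Lemma~\ref{L4.3}, the data $(\lambda-\gamma,w)$ obey (i)--(iii), and $\calE(\lambda-\gamma)=\calE(\lambda)$. By Proposition~\ref{P4.2}, they belong to some $\tilde q\in L^2$ with $\frac14\norm{\tilde q}_2^2\le\calW(w)+\calE(\lambda)$.

By Marchenko's theorem, $q=\tilde q+\gamma$. Both $q$ and $\tilde q$ lie in $L^2$, so $\gamma=0$. This proves (iii), and the two inequalities together give \eqref{1.5}.
\end{proof}

\section{Weyl Solutions and Jost Functions}\label{s5}

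From now on, $q\in L^2(\bbR)$. Let $d\sigma=dE/(\pi(1+E^2))$. We call a zero-free analytic function $F$ on $\bbC_+$ outer if $\log\abs F$ is the Poisson integral of a function in $L^1(d\sigma)$. Outer functions are of bounded type and form a group under multiplication. Nonzero Herglotz functions are outer.

We will use Krein's theorem \cite[Lecture~16]{Lev}: an entire function $F$ of bounded type in both half-planes has exponential type and obeys $\int\log^+\abs F\,d\sigma<\infty$. If such an $F$ is real and zero-free, then $F=Ce^{cz}$ with $c$ real, and the integral condition forces $c=0$. Thus:
\begin{equation}\label{5.1}
\text{a real entire zero-free function of bounded type in $\bbC_+$ is constant.}
\end{equation}

For $s\in\bbR$, let $\lambda_n$ be the Dirichlet eigenvalues of $H_q$ on $(s,\infty)$, and put $\delta_n=\lambda_n-\alpha_n-s$. After a translation, Theorem~\ref{T1.1} and Lemma~\ref{L4.3} give
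\begin{equation}\label{5.2}
\abs{\delta_n}\le Cn^{-1/3}\log(n+1)
\end{equation}
with $C$ depending only on a bound for $\norm q_2$. Hence $\sum\abs{\delta_n}\alpha_n^{-2}<\infty$, and the product
\begin{equation}\label{5.3}
F_s(z)=\prod_n\frac{\lambda_n-z}{\alpha_n+s-z}\,e^{-\delta_n/\alpha_n}
\end{equation}
converges. The function $\Ai(s-z)F_s(z)$ is real entire, and its zeros are simple and lie exactly at the $\lambda_n$.

\begin{proposition}\label{P5.1}
Each $F_s$ is outer. The solution $\psi$ described in Section~\ref{s1} exists and is unique up to a real constant factor. For each $s$, there is a real $C_s\ne0$ with
\begin{equation}\label{5.4}
\psi(s,z)=C_s\Ai(s-z)F_s(z)
\end{equation}
\end{proposition}

\begin{proof}
Let $\xi(t)=\#\{n:\alpha_n+s\le t\}-\#\{n:\lambda_n\le t\}$. By \eqref{5.2} and \eqref{1.3}, $\xi(t)=O(\log(2+\abs t))$, so $\xi\in L^2(d\sigma)$. Up to a real constant,
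\[
\log F_s(z)=\int\Bigl(\frac1{t-z}-\frac t{1+t^2}\Bigr)\xi(t)\,dt
\]
After a conformal map to the disk, $\log F_s$ therefore lies in $H^2$. So $F_s$ is outer.

Let $m_+$ be the Weyl function on $(0,\infty)$. It is meromorphic, with simple poles at the Dirichlet eigenvalues. Thus the initial values
\begin{equation}\label{5.5}
\psi(0,z)=\Ai(-z)F_0(z),\qquad\psi'(0,z)=m_+(z)\psi(0,z)
\end{equation}
are real entire and have no common zero. They define a solution with the required properties. Uniqueness follows from \eqref{5.1}.

To prove \eqref{5.4}, fix $y<\min(0,s)$, and let $R(x,y;z)$ be the Green's function of $H_q$. Then
\[
\frac{\psi(s,z)}{\psi(0,z)}=\frac{R(s,y;z)}{R(0,y;z)}
\]
By polarization, $R(x,y;\cdot)$ is a linear combination of Herglotz functions. So this ratio is of bounded type. The case $q=0$ shows the same for $\Ai(s-z)/\Ai(-z)$. Hence \eqref{5.1} applies to $\psi(s,z)/(\Ai(s-z)F_s(z))$.
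\end{proof}

\begin{lemma}\label{L5.2}
Normalize $\psi$ by \eqref{5.5}. If $q_j\to q$ weakly in $L^2(\bbR)$, then $\rho_{q_j}\to\rho_q$ vaguely.
\end{lemma}

\begin{proof}
By the Volterra integral equation, solutions with fixed initial data at $0$ converge locally uniformly, as do their derivatives. The Weyl disks for $q$ shrink to points, so the Weyl functions $m_{\pm}$ of the two half-lines converge locally uniformly on $\bbC_+$.

The trace of the Weyl matrix at $0$ is the Herglotz function $(m_+m_--1)/(m_++m_-)$. Its representing measure is
\[
\bigl(\psi(0,E)^2+\psi'(0,E)^2\bigr)\,d\rho_q(E)
\]
So these measures converge vaguely. It remains to show that the positive factors in front of $d\rho_{q_j}$ converge locally uniformly.

By Lemma~\ref{L3.2} and the uniform bound \eqref{5.2}, the functions $\psi(0,z)$ converge locally uniformly on $\bbC$. The Herglotz functions $m_+$ converge on $\bbC_+$ and their poles converge, so they converge locally uniformly away from the limiting poles. By the maximum principle, the entire functions $\psi'(0,z)$ also converge locally uniformly.
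\end{proof}

Suppose now that $q$ vanishes on $(-\infty,-L_0]$. For $z\in\bbC_+$, the free solution which is $L^2$ at $-\infty$ is
\[
e(x,z)=\Bi(x-z)+i\Ai(x-z)
\]
Define the Jost function by
\begin{equation}\label{5.6}
a(z)=\pi\bigl(\psi(x,z)e'(x,z)-\psi'(x,z)e(x,z)\bigr),\qquad x\le-L_0
\end{equation}
It is entire and does not depend on $x$. For real $t$, write
\[
\Bi(-t)+i\Ai(-t)=M(t)e^{i\Theta(t)}
\]
with $M>0$ and $\Theta(-\infty)=0$. It is classical that $\Theta$ is increasing and
\begin{equation}\label{5.7}
\Theta(\alpha_n)=\pi n,\qquad\Theta'(t)\sim\sqrt t\quad\text{as }t\to\infty
\end{equation}

\begin{proposition}\label{P5.3}
The function $a$ is outer and has no real zeros. Write $a(E)=\abs{a(E)}e^{-i\theta(E)}$ with $\theta$ real analytic on $\bbR$. Then, for $x\le-L_0$,
\begin{equation}\label{5.8}
\psi(x,E)=\abs{a(E)}\,M(E-x)\sin\bigl(\Theta(E-x)+\theta(E)\bigr)
\end{equation}
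Moreover, $d\rho_q=\abs{a(E)}^{-2}\,dE$.
\end{proposition}

\begin{proof}
Fix $L\ge L_0$. At the point $x=-L$, consider the Herglotz functions
\[
m=\frac{\psi'}{\psi},\qquad m^0=\frac{\Ai'(x-z)}{\Ai(x-z)},\qquad m_-^0=-\frac{e'}{e}
\]
Since $\Ai\Bi'-\Ai'\Bi=1/\pi$, we have
\begin{equation}\label{5.9}
-\frac1{m^0+m_-^0}=\pi\Ai(-L-z)\,e(-L,z)
\end{equation}
Together with \eqref{5.4} and \eqref{5.6}, this gives
\begin{equation}\label{5.10}
a=C_{-L}\,F_{-L}\,\frac{m+m_-^0}{m^0+m_-^0}
\end{equation}
So $a$ is outer.

For real $E$ and $x\le-L_0$, write $\psi=c_1\Ai(x-E)+c_2\Bi(x-E)$, where $c_1,c_2$ are real and not both zero. Then $a(E)=c_1-ic_2\ne0$, and \eqref{5.8} follows.

For such $x$, the Herglotz function $R(x,x;z)=\pi\psi(x,z)e(x,z)/a(z)$ has representing measure $\psi(x,E)^2\,d\rho_q(E)$. It is continuous up to the real axis, where its imaginary part is $\pi\psi(x,E)^2\abs{a(E)}^{-2}$ by \eqref{5.8}. Since $x\le-L_0$ is arbitrary, this identifies $\rho_q$.
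\end{proof}

\section{The Whole-Line Theorem}\label{s6}

We recall some standard facts about $\calH$. Under the Cayley transform, it becomes $H^{1/2}$ of the circle modulo constants. In particular, its representatives with $\int f\,d\sigma=0$ embed compactly in $L^2(d\sigma)$. Harmonic conjugation is an isometry of $\calH$ onto itself, and $C_c^\infty(\bbR)$ is dense in $\calH$. Finally, the Lebedev--Milin inequality gives an absolute constant $C$ with
\begin{equation}\label{6.1}
\log\int e^f\,d\sigma\le\int f\,d\sigma+C[f]^2
\end{equation}

\begin{proposition}\label{P6.1}
If $q$ vanishes on $(-\infty,-L_0]$, then $d\rho_q=e^f\,dE$ with $[f]^2\le2\pi^2\norm q_2^2$.
\end{proposition}

\begin{proof}
Let $\theta$ be as in Proposition~\ref{P5.3}, and let $\lambda_n$ be the Dirichlet eigenvalues on $(-L,\infty)$. Fix $T$ and $\eta>0$, and let $L\to\infty$.

By \eqref{5.8}, the eigenvalues are the solutions of $\Theta(L+\lambda)+\theta(\lambda)\in\pi\bbZ$. On $[-T,T]$, the derivative of the left side is $(1+o(1))\sqrt L$. So the eigenvalues there have spacing $(1+o(1))\pi/\sqrt L$, and they obey
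\begin{equation}\label{6.2}
\Theta(L+\lambda_n)+\theta(\lambda_n)=\pi(n+k_L)
\end{equation}
for an integer $k_L$ independent of $n$.

The integers $k_L$ are bounded. Indeed, $\psi(\cdot,\lambda_n)$ has $n-1$ zeros in $(-L,\infty)$. A bounded number of them lie in $[-L_0,\infty)$, and by \eqref{5.8} there are $\Theta(L+\lambda_n)/\pi+O(1)$ others. Comparing \eqref{6.2} with \eqref{5.7}, we find that
\[
\lambda_n+L-\alpha_n=L^{-1/2}\bigl(\pi k_L-\theta(\lambda_n)+o(1)\bigr)
\]
uniformly for $\abs{\lambda_n}\le T$. If also $\abs{\lambda_m}\le T$ and $\abs{\lambda_m-\lambda_n}\ge\eta$, then
\[
G\biggl(\frac{\lambda_m-\lambda_n}{\alpha_m-\alpha_n}\biggr)
=\frac1{2L}\biggl[\biggl(\frac{\theta(\lambda_m)-\theta(\lambda_n)}{\lambda_m-\lambda_n}\biggr)^2+o(1)\biggr]
\]
By \eqref{1.5}, translated to $(-L,\infty)$, the sum of these terms is at most $\frac14\norm q_2^2$. It is a Riemann sum. Letting $L\to\infty$, and then $\eta\downarrow0$ and $T\to\infty$, we obtain
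\begin{equation}\label{6.3}
\frac1{2\pi^2}[\theta]^2\le\frac14\norm q_2^2
\end{equation}

Since $a$ is outer, $\log a$, viewed on the disk, lies in $H^p$ for $p<1$. Its boundary values $\log\abs a-i\theta$ are integrable, by \eqref{6.3}. So $\log a\in H^1$ by Smirnov's theorem, and $\log\abs a$ is a harmonic conjugate of $\theta$. Hence $f=-2\log\abs a$ obeys $[f]=2[\theta]$. The result follows from \eqref{6.3} and Proposition~\ref{P5.3}.
\end{proof}

\begin{proposition}\label{P6.2}
For every real $q\in L^2(\bbR)$, we have $d\rho_q=e^{f_q}\,dE$ with
\begin{equation}\label{6.4}
[f_q]^2\le2\pi^2\norm q_2^2
\end{equation}
If $q_j\to q$ weakly in $L^2(\bbR)$, then $f_{q_j}\to f_q$ weakly in $\calH$.
\end{proposition}

\begin{proof}
Use the normalization \eqref{5.5}. Suppose that $q_j\to q$ weakly, and that $d\rho_{q_j}=e^{c_j+g_j}\,dE$, where the $c_j$ are constants, $\int g_j\,d\sigma=0$, and $[g_j]$ is bounded. Any subsequence has a further subsequence along which $g_j\to g$ weakly in $\calH$ and almost everywhere. By \eqref{6.1}, $e^{g_j}$ is bounded in $L^2(d\sigma)$, so $e^{g_j}\to e^g$ in $L^1(d\sigma)$.

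The measure $\rho_q$ is nonzero and locally finite. So Lemma~\ref{L5.2} shows that, along this subsequence, $c_j$ has a finite limit $c$, and $d\rho_q=e^{c+g}\,dE$. In particular, $g$ does not depend on the subsequence.

Apply this first to $q_j=q\chi_{(-j,\infty)}$. With Proposition~\ref{P6.1}, it gives the form of $\rho_q$ and the bound \eqref{6.4}. In view of \eqref{6.4}, the same argument then applies to any weakly convergent sequence.
\end{proof}

\begin{proposition}\label{P6.3}
For every $f\in\calH$, there is a real $q\in L^2(\bbR)$ with $f_q=f$ in $\calH$ and $2\pi^2\norm q_2^2\le[f]^2$.
\end{proposition}

\begin{proof}
For real $\theta\in C_c^\infty(\bbR)$, let
\[
\Phi(z)=-\frac1\pi\int\frac{\theta(t)}{t-z}\,dt,\qquad f(E)=-2\Real\Phi(E+i0)
\]
Then $\Ima\Phi(E+i0)=-\theta(E)$. So $[f]=2[\theta]$, and such $f$ are dense in $\calH$. By weak compactness and Proposition~\ref{P6.2}, it is enough to treat these $f$.

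For large $L$, set
\[
\nu_n=\alpha_n-L,\qquad\lambda_n=\nu_n-L^{-1/2}\theta(\nu_n),\qquad w_n=1
\]
The $\lambda_n$ increase, and only finitely many of them differ from $\nu_n$. By Theorem~\ref{T1.1}, these are the Dirichlet data on $(-L,\infty)$ of some $q_L\in L^2(-L,\infty)$. Extend $q_L$ by zero to $\bbR$. As $\theta$ is Lipschitz, \eqref{1.5} gives
\[
\frac14\norm{q_L}_2^2=\frac{1+o(1)}{2L}\sum_{m\ne n}\biggl(\frac{\theta(\nu_m)-\theta(\nu_n)}{\nu_m-\nu_n}\biggr)^2
\]
On bounded sets, the $\nu_n$ have spacing $(1+o(1))\pi/\sqrt L$. Every interval $[t,t+1]$ contains at most $C\sqrt{L(1+\abs t)}$ of them. So for large $T$, the pairs with one point outside $[-T,T]$ contribute $O(T^{-1/2})$, uniformly in $L$. Therefore
\begin{equation}\label{6.5}
\frac14\norm{q_L}_2^2\to\frac1{2\pi^2}[\theta]^2=\frac1{8\pi^2}[f]^2
\end{equation}

Next we compute the Jost function $a_L$ of $q_L$ from \eqref{5.10}. All estimates are locally uniform in $z\in\bbC_+$. Up to a constant factor, $F_{-L}$ is the finite product
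\[
\prod_n\biggl(1-\frac{L^{-1/2}\theta(\nu_n)}{\nu_n-z}\biggr)
\]
which tends to $e^{\Phi(z)}$, again by Riemann sums.

Both $m$ and $m^0$ equal $i\sqrt z+o(1)$ as $z\to i\infty$ \cite{Atk}. Their difference is therefore determined by their measures:
\[
m(z)-m^0(z)=\sum_n\Bigl(\frac1{\lambda_n-z}-\frac1{\nu_n-z}\Bigr)
\]
This sum has $O(\sqrt L)$ nonzero terms, each $O(L^{-1/2})$, so it is bounded. By \eqref{5.9} and the asymptotics of the Airy functions, $1/(m^0+m_-^0)=O(L^{-1/2})$. Hence the last factor in \eqref{5.10} tends to $1$, and suitable constant multiples of $a_L$ converge to $e^\Phi$.

Since $a_L$ is outer, the Poisson integral of $f_{q_L}$ is $-2\log\abs{a_L}$. Modulo constants, it converges to $-2\Real\Phi$, which is the Poisson integral of $f$. Let $q$ be a weak limit point of $q_L$. Then $f_q=f$ by Proposition~\ref{P6.2}, and \eqref{6.5} gives the bound on $\norm q_2$.
\end{proof}

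The last ingredient is a uniqueness theorem of Eckhardt \cite[Thm.~4.1]{Eck}, which we use in the following form. Let $V,\tilde V\in L^1_{\mathrm{loc}}(\bbR)$ be real and limit point at both ends. Suppose they have nontrivial real entire solutions $\psi,\tilde\psi$ that are $L^2$ at $+\infty$, and that
\begin{equation}\label{6.6}
\frac{\psi(0,z)-i\psi'(0,z)}{\tilde\psi(0,z)-i\tilde\psi'(0,z)}
\end{equation}
is of bounded type in $\bbC_+$. If the associated spectral measures agree, then $V$ is a translate of $\tilde V$.

\begin{proof}[Proof of Theorem~\ref{T1.2}]
By Propositions~\ref{P6.2} and \ref{P6.3}, $q\mapsto f_q$ maps real $L^2(\bbR)$ onto $\calH$.

Suppose $f_q=f_{\tilde q}$ in $\calH$. After multiplying $\tilde\psi$ by a constant, the two spectral measures agree. The numerator of \eqref{6.6} is $\psi(0,z)(1-im_+(z))$, and the denominator has the same form. So \eqref{6.6} is of bounded type by \eqref{1.6}. Hence $x+q(x)=x+s+\tilde q(x+s)$ for some real $s$. Since $q,\tilde q\in L^2$, we get $s=0$ and $q=\tilde q$. The map is thus a bijection, and the inequalities in Propositions~\ref{P6.2} and \ref{P6.3} combine to give \eqref{1.8}.

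The map is weakly sequentially continuous by Proposition~\ref{P6.2}. So is its inverse, by \eqref{1.8}, weak compactness, and injectivity. In a Hilbert space, weak convergence together with convergence of norms implies norm convergence. Therefore \eqref{1.8} shows that the map and its inverse are norm continuous.
\end{proof}

\end{document}
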